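# Exponential functionals of Brownian motion with parabolic drift and the toy model at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The free energy of a particle in a Wiener potential with a constant force is known exactly. Adding a harmonic well gives the toy model of Villain *et al.*, whose free energy has been known only in the limit of zero temperature. We obtain the Laplace transform of its partition function at every temperature, on an interval, a half-line and the whole line. On the line, the mean free energy and the replicated partition function reduce to single contour integrals involving an explicit deformation of the Airy function. We deduce the low-temperature expansion, and the exact energy decay for the viscous Burgers equation with white-noise initial data.

---

Let $(W_x,\ x\in\mathbb R)$ be a two-sided Brownian motion with $W_0=0$ and $E(W_x^2)=2|x|$. This paper is about the functionals

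$$Z_L^{(\mu)}=\int_0^L dx\ e^{\,W_x-\mu x-cx^2}. \tag{1}$$

For $c=0$ they occur in finance and in the theory of one-dimensional random media, and their laws are known [2, 3, 4]. Comtet, Monthus and Yor [1] treated them as partition functions. They computed the distribution of the free energy, its mean and its asymptotic expansion, and justified the replica method (see also [5, 6]). The theory has since been extended to Lévy processes [7]. These solutions use the stationarity of the increments of the exponent, which is lost when $c>0$.

In physics, the case $c>0$ is the toy model for an interface in a random field [8]. Its ground state is the maximum of a Brownian motion minus a parabola. This was described with Airy functions by Daniels and Skyrme [11] and Groeneboom [12]; see also [13, 14], and [15] for the equivalent inviscid Burgers problem. At positive temperature, the known results are identities for the thermal cumulants of the position [9], variational approximations [10], and the leading thermal corrections due to nearly degenerate minima [16, 17, 18]. To our knowledge, neither the law of the free energy nor its mean has been found at any positive temperature.

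Here we determine both for every $c>0$. The law is obtained through its Laplace transform. The formulae involve a new special function, which is given explicitly but which we do not reduce to classical ones.

## 1. Physical motivation: a Wiener potential in a harmonic well

A particle at inverse temperature $\beta$ moves in the potential

$$U(x)=\tfrac12 g x^2+g_1x+\sqrt\sigma\,B_x ,\qquad g>0, \tag{2}$$

where $B$ is a standard Brownian motion. Set

$$\alpha=\frac{\beta^2\sigma}{2},\qquad \mu=\frac{2g_1}{\beta\sigma},\qquad c=\epsilon^3=\frac{2g}{\beta^3\sigma^2}. \tag{3}$$

By scaling, $\int_0^{L/\alpha}e^{-\beta U}dx$ has the law of $Z_L^{(\mu)}/\alpha$. The parameter $\epsilon$ is the temperature in reduced units. The toy model proper lives on the whole line, with $g_1=0$. Its free energy is

$$F=-\frac1\beta(\ln Z-\ln\alpha),\qquad Z=\int_{-\infty}^{\infty}dx\ e^{\,W_x-cx^2}. \tag{4}$$

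To describe the solution, take independent exponential variables $e_1,e_2,\dots$ of mean one, and put

$$M_n=\sum_{k\le n}\frac{e_k}{k},\qquad S_n=\sum_{k,l\le n}\min(k,l)\,\frac{e_ke_l}{k^2l^2},\qquad M_0=S_0=0. \tag{5}$$

The limits $G=\lim(M_n-\ln n)$ and $S=\lim S_n$ exist almost surely. The variable $G$ has the Gumbel law, $E(e^{-bG})=\Gamma(1+b)$ for $b>-1$. By Minkowski's inequality, $S$ has moments of all positive orders. We define

$$\mathcal A(z)=E\Big[e^{-\epsilon^3S}\,\mathrm{Ai}(z+2\epsilon G)\Big]. \tag{6}$$

We shall prove that, for every $\epsilon>0$,

$$\boxed{\ E(\ln Z)=-\gamma-\frac1{2\pi i\,\epsilon}\int_{\mathcal C}\frac{z\,dz}{\mathcal A(z+i\pi\epsilon)\,\mathcal A(z-i\pi\epsilon)}\ } \tag{7}$$

Here $\gamma$ is Euler's constant and $\mathcal C$ is any upward vertical line with $\mathrm{Re}\,z>\epsilon(3\ln\epsilon-1)$. The Daniels–Skyrme formula is the leading term of (7) as $\epsilon\to0$.

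Section 2 identifies $\mathcal A$ as a spectral determinant. Section 3 gives the law of the partition function on an interval, a half-line and the line, in (21), (26) and (27). Section 4 proves the replica formula (32), which contains (7), and draws its consequences.

We write $[u,v]=uv'-u'v$ for the Wronskian. The letters $C,\delta$ denote positive constants, which may depend on $c$ except in the Appendix. Standard facts on Airy and Bessel functions are taken from [20].

## 2. A deformed Airy function

For complex $z$ and real $a$, with $a_-=\max(-a,0)$,

$$|\mathrm{Ai}^{(j)}(z+a)|\le C_j(1+|z|+|a|)^j\exp\Big(-\tfrac23\mathrm{Re}\,z^{3/2}+a_-|z|^{1/2}\Big). \tag{8}$$

The case $a=0$ is classical. The general case follows because the $a$-derivative of $\frac23\mathrm{Re}(z+a)^{3/2}$ is $\mathrm{Re}\sqrt{z+a}$, which is nonnegative, and is at most $|z|^{1/2}$ for $a\le0$.

Since $E(e^{bG_-})\le1+\Gamma(1+b)$ for $b\ge0$, the bound (8) shows that $\mathcal A$ is a real entire function of order at most $3/2$. We put

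$$D(\lambda)=\mathcal A(-\lambda/\epsilon^2)$$

and relate $D$ to the equation

$$Hu=\lambda u,\qquad H=-\frac{d^2}{dy^2}+e^y-cy. \tag{9}$$

The potential tends to $+\infty$ at both ends. Hence $H$ has simple eigenvalues $\lambda_0<\lambda_1<\cdots$ and an orthonormal basis of real eigenfunctions $\varphi_k$. Also $\lambda_0\ge c(1-\ln c)$, the minimum of the potential.

### 2.1 The solution that decays at $-\infty$

With $\xi=-(\lambda+cy)/\epsilon^2$, define

$$f_\lambda(y)=\sum_{n\ge0}\frac{e^{ny}}{n!^2}\,E\Big[e^{-cS_n}\,\mathrm{Ai}(\xi+2\epsilon M_n)\Big]. \tag{10}$$

Since $M_n\ge0$, the bound (8) shows that the series converges locally uniformly in $(y,\lambda)\in\mathbb C^2$, and that

$$f_{\lambda-2\pi ic}(y+2\pi i)=f_\lambda(y),\qquad f_\lambda(y)\sim\mathrm{Ai}(\xi)\quad(y\to-\infty). \tag{11}$$

Let us check that $f_\lambda$ solves (9), that is, $f''=(e^y+\epsilon^2\xi)f$. The coefficient of $e^{ny}$ in (10) equals

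$$\frac1{2\pi i}\int_{\mathrm{Re}\,w=1}e^{w^3/3-\xi w}\,\Theta_n(w)\,dw,\qquad \Theta_n(w)=\frac1{n!^2}E\big(e^{-2\epsilon wM_n-cS_n}\big).$$

In this representation $d/dy$ acts on $\Theta_n$ as $n+\epsilon w$, and multiplication by $\xi$ acts as $w^2+\partial_w$. So we need

$$(n^2+2n\epsilon w)\Theta_n-\epsilon^2\Theta_n'=\Theta_{n-1},\qquad n\ge1 .$$

With $s=e_n/n^2$ we have $M_n=M_{n-1}+ns$ and $S_n=S_{n-1}+2sM_{n-1}+ns^2$. Therefore

$$\Theta_n(w)=\int_0^\infty ds\ e^{-n^2s-2n\epsilon ws-ncs^2}\,\Theta_{n-1}(w+\epsilon^2s).$$

The operator $\partial_s-\epsilon^2\partial_w$ multiplies the integrand by $-(n^2+2n\epsilon w)$. Integration over $s$ gives the required relation.

Now let $\lambda$ be real and $y\to+\infty$. The weights $e^{ny}/n!^2$ add up to $I_0(2e^{y/2})$. They are proportional to the squares of Poisson weights of mean $e^{y/2}$, so they concentrate on $\ln n=y/2+o(1)$. The argument of $\mathrm{Ai}$ in (10) is $-\lambda/\epsilon^2+2\epsilon(M_n-y/2)$, and $\mathrm{Ai}$ is bounded on $\mathbb R$. Bounded convergence gives

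$$\lim_{y\to+\infty}\frac{f_\lambda(y)}{I_0(2e^{y/2})}=D(\lambda). \tag{12}$$

### 2.2 The solution that decays at $+\infty$, and the spectral determinant

Put $r=2e^{y/2}$, so that $|\mathrm{Im}\,y|\le\pi$ corresponds to $\mathrm{Re}\,r\ge0$. The function

$$\chi_\lambda(y)=\sqrt{2\pi/r}\ e^{-r}\,\eta(r) \tag{13}$$

solves (9) when $\eta''-2\eta'=q\eta$, where $q(r)=-\big(\frac14+4\lambda+8c\ln\frac r2\big)/r^2$. We take for $\eta$ the solution of

$$\eta(r)=1+\frac12\int_0^\infty ds\,(1-e^{-2s})\,q(r+s)\,\eta(r+s).$$

Iteration gives, for $\mathrm{Re}\,r\ge0$ and $|r|\ge2$,

$$|\eta-1|,\ |\eta'|\ \le\ e^{Q}-1,\qquad Q=\int_0^\infty|q(r+s)|\,ds\le C\,\frac{1+|\lambda|+\ln|r|}{|r|}. \tag{14}$$

Thus $\chi_\lambda(y)$ is entire in $\lambda$. It extends to an entire function of $y$, because (9) has entire coefficients.

We have $(f_\lambda/\chi_\lambda)'=[\chi_\lambda,f_\lambda]/\chi_\lambda^2$, and $\int^y\chi_\lambda^{-2}\sim e^{2r}/2\pi$ as $y\to+\infty$. On the other hand, (12) gives $f_\lambda/\chi_\lambda=(D(\lambda)+o(1))\,e^{2r}/2\pi$. Hence

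$$[\chi_\lambda,f_\lambda]=D(\lambda), \tag{15}$$

first for real $\lambda$, and then for all $\lambda$ by analyticity.

The kernel of $(H-\lambda)^{-1}$ is therefore $f_\lambda(y\wedge y')\chi_\lambda(y\vee y')/D(\lambda)$. It follows that the zeros of $D$ are exactly the $\lambda_k$, and that they are simple. At a zero, $\chi_{\lambda_k}=\kappa_kf_{\lambda_k}$ with $\kappa_k$ real and nonzero. The residue of the resolvent gives

$$\varphi_k(y)\varphi_k(y')=-\frac{\kappa_k}{D'(\lambda_k)}\,f_{\lambda_k}(y)f_{\lambda_k}(y'). \tag{16}$$

### 2.3 An identity at the zeros of $D$

The constants $\kappa_k$ can be expressed through $D$ alone. We compare solutions related by a complex symmetry of the equation. This idea goes back to Sibuya and Voros and underlies the ODE/IM correspondence [19].

The two functions $\chi^\pm(y)=\chi_{\lambda\mp i\pi c}(y\pm i\pi)$ both solve $u''=-(e^y+cy+\lambda)u$. By (13) and (14), as $y\to+\infty$ along the real axis,

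$$\chi^+\chi^-\sim 2\pi/r,\qquad (\chi^\pm)'/\chi^\pm\sim\mp ir/2 .$$

Hence $[\chi^+,\chi^-]=2\pi i$ identically.

Replace $y$ by $y+i\pi$ and take $\lambda=\lambda_k-i\pi c$. Then $\chi^+$ becomes $\chi_{\lambda_k-2\pi ic}(y+2\pi i)$. By (11), $\chi^-$ becomes

$$\chi_{\lambda_k}(y)=\kappa_k\,f_{\lambda_k-2\pi ic}(y+2\pi i).$$

Using (15), and then complex conjugation, we find

$$\kappa_k\,D(\lambda_k\pm2\pi ic)=\mp2\pi i. \tag{17}$$

### 2.4 Growth along vertical lines

The function $D$ is real, has order less than $2$, and has only real zeros. Hadamard's factorization therefore gives, for real $x,v,v'$ with $D(x+iv')\neq0$,

$$\left|\frac{D(x+iv)}{D(x+iv')}\right|^2=\prod_k\frac{(x-\lambda_k)^2+v^2}{(x-\lambda_k)^2+v'^2}. \tag{18}$$

Let $N(\Lambda)$ be the number of eigenvalues below $\Lambda$. The bound on the order implies $N(\Lambda)=O(\Lambda^{7/4})$. On $[-\Lambda/2c,0]$ the potential is at most $1+\Lambda/2$, so the min-max principle gives $N(\Lambda)\ge\delta\Lambda^{3/2}$ for large $\Lambda$.

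Fix $x<\lambda_0$ and take $v'=0$. All factors in (18) are at least $1$, and $N(x+|v|)$ of them are at least $2$. Thus

$$|D(x+iv)|\ge\delta\,e^{\delta|v|^{3/2}}. \tag{19}$$

## 3. Distribution of the partition function and of the free energy

### 3.1 Case of a finite sample

Write $\mu=2ct$, and set

$$Y_x=y+W_x-2ctx-cx^2,\qquad h(y,t)=cty+\tfrac13c^2t^3 .$$

As in the zero-temperature problem [12, 13], we remove the parabola by the Cameron–Martin formula. The density of the law of $Y$ on $[0,L]$ with respect to that of $y+W$ is

$$\exp\Big(-c\!\int_0^L\!(t+x)\,dY_x-c^2\!\int_0^L\!(t+x)^2dx\Big)=\exp\Big(h(y,t)-h(Y_L,t+L)+c\!\int_0^L\!Y_x\,dx\Big).$$

Let $K_L$ be the kernel of $e^{-LH}$. For any measurable $u\ge0$, the Feynman–Kac formula now yields

$$E\Big[e^{-e^yZ_L^{(\mu)}}u(Y_L)\Big]=e^{h(y,t)}\int dy'\,K_L(y,y')\,e^{-h(y',t+L)}\,u(y'). \tag{20}$$

Take $u=1$ and insert (16) and (17) into the eigenfunction expansion of $K_L$. With $\mu_L=\mu+2cL$, we obtain for all $p>0$

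$$E\big(e^{-pZ_L^{(\mu)}}\big)=2\pi i\,p^{\mu/2}e^{(\mu^3-\mu_L^3)/24c}\int dy'\,e^{-\mu_Ly'/2}\sum_k\frac{e^{-\lambda_kL}\,f_{\lambda_k}(\ln p)\,f_{\lambda_k}(y')}{D'(\lambda_k)\,D(\lambda_k+2\pi ic)}. \tag{21}$$

This is the counterpart for $c>0$ of the Bessel expansion in [1, 4]. The sum is to be performed before the integral.

### 3.2 Case of the half-line

The variable $Z_\infty^{(\mu)}$ has finite moments of all real orders. For positive orders this follows from Minkowski's inequality, and for negative orders from Jensen's inequality on $[0,1]$. Put

$$\phi(y,t)=E\exp\big(-e^yZ_\infty^{(2ct)}\big),\qquad \psi=e^{-h}\phi .$$

The function $\phi$ is smooth and increases with $t$. It tends to $1$ as $y\to-\infty$, and decays faster than any exponential as $y\to+\infty$. The Markov property and (20) give

$$\psi(y,t)=\int dy'\,K_L(y,y')\,\psi(y',t+L),\qquad\text{hence}\qquad\partial_t\psi=H\psi. \tag{22}$$

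For $t<0$, the function $\psi(\cdot,t)$ is square integrable. By (22) there are real numbers $b_k$ such that

$$\psi(\cdot,t)=\sum_kb_k\,e^{\lambda_kt}\,\varphi_k\quad\text{in }L^2,\qquad t<0. \tag{23}$$

We shall use two bounds:

$$\psi(y,t)\le Ce^{\lambda_0t}\quad(t\le-2,\ y\in\mathbb R),\qquad \psi(y,t)\le Ce^{-c^2t^3/3}\quad(t\ge-2,\ y\ge0). \tag{24}$$

The first holds because $\psi(\cdot,t)=e^{-H}e^{(t+2)H}\psi(\cdot,-1)$ and $e^{-H}$ is bounded from $L^2$ to $L^\infty$. For the second, use $\phi\le1$ when $t\ge0$, and $\phi(y,t)\le\phi(y,0)\le Ce^{-2cy}$ when $t\le0$.

For $\mathrm{Re}\,\lambda<\lambda_0$, consider

$$R_\lambda(y)=\int_{-\infty}^\infty dt\ e^{-\lambda t}\,\psi(y,t).$$

The integral converges locally uniformly, by (24) and $\psi\le e^{-h}$. By (22), $R_\lambda$ solves (9) weakly, hence classically. By (24) it is bounded for $y\ge0$. It is therefore a multiple of $\chi_\lambda$.

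For such $\lambda$, the function $f_\lambda$ has no real zero $y_0$. Otherwise $f_\lambda1_{y<y_0}$ would have Rayleigh quotient $\lambda$, which is impossible. Since $\chi_\lambda/f_\lambda\to0$ at $+\infty$, (15) integrates to $\chi_\lambda/D(\lambda)=f_\lambda\int_y^\infty f_\lambda^{-2}$.

To find the multiple, take $\lambda$ real and let $y\to-\infty$. The range $t<0$ contributes a bounded amount to $R_\lambda$. For $t\ge0$ we have $\phi(y,0)\le\phi(y,t)\le1$, and $\phi(y,0)\to1$. Laplace's method gives

$$R_\lambda(y)\sim\epsilon^{-2}\int_0^\infty e^{\xi w-w^3/3}dw\sim\epsilon^{-2}\sqrt\pi\,\xi^{-1/4}e^{\frac23\xi^{3/2}} .$$

By (11), $f_\lambda\int_y^\infty f_\lambda^{-2}\sim\epsilon^{-1}\sqrt\pi\,\xi^{-1/4}e^{\frac23\xi^{3/2}}$. We conclude, using analyticity in $\lambda$, that

$$R_\lambda(y)=\frac{\chi_\lambda(y)}{\epsilon D(\lambda)}=\frac{f_\lambda(y)}{\epsilon}\int_y^\infty\frac{dy'}{f_\lambda(y')^2},\qquad\mathrm{Re}\,\lambda<\lambda_0. \tag{25}$$

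Fix $y$ and $\lambda_*<\lambda_0$. For $t\le-3$, the proof of (24) also bounds every $t$-derivative of $\psi$ by a multiple of $e^{\lambda_0t}$. For $t\ge-3$, the $t$-derivatives of $\phi$ are bounded, as one sees by differentiating under the expectation. So $e^{-\lambda_*t}\psi(y,t)$ is a Schwartz function of $t$. Fourier inversion gives, for all $p>0$ and all real $\mu$, the absolutely convergent formula

$$\boxed{\ E\big(e^{-pZ_\infty^{(\mu)}}\big)=\frac{p^{\mu/2}e^{\mu^3/24c}}{2\pi i\,\epsilon}\int_{\lambda_*-i\infty}^{\lambda_*+i\infty}d\lambda\ e^{\lambda\mu/2c}\,f_\lambda(\ln p)\int_{\ln p}^\infty\frac{dy}{f_\lambda(y)^2}\ } \tag{26}$$

This takes the place of Dufresne's inverse gamma law [2] when $c>0$.

### 3.3 Case of the whole line

The two halves of the line contribute independently to $Z$. Hence

$$E\big(e^{-pZ}\big)=\left[\frac1{2\pi i\,\epsilon}\int_{\lambda_*-i\infty}^{\lambda_*+i\infty}d\lambda\ f_\lambda(\ln p)\int_{\ln p}^\infty\frac{dy}{f_\lambda(y)^2}\right]^2. \tag{27}$$

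This determines the law of the free energy. For $\mathrm{Re}\,s>0$,

$$E\big(e^{s\beta F}\big)=\frac{\alpha^s}{\Gamma(s)}\int_0^\infty dp\ p^{s-1}E\big(e^{-pZ}\big).$$

The correlations of the Gibbs density $\omega(x)=e^{W_x-cx^2}/Z$ follow by the argument used in [6] for a box. For $x_1<\dots<x_j$, measure the potential from its value at $x_1$ and write $Z^{-j}=\Gamma(j)^{-1}\int dy_1\,e^{jy_1}\exp(-e^{y_1}Z)$. Apply (20) between consecutive points. Since $h$ is odd in $t$, the result is

$$E\prod_{i=1}^j\omega(x_i)=\frac1{\Gamma(j)}\int_{\mathbb R^j}dy\ e^{y_1+\dots+y_j}\,\psi(y_1,-x_1)\,\psi(y_j,x_j)\prod_{i<j}K_{x_{i+1}-x_i}(y_i,y_{i+1}). \tag{28}$$

The functions $K_L$ and $\psi$ were computed in (21) and (26). The case $j=1$ is the positive-temperature analogue of Chernoff's density [12].

## 4. Mean free energy from the replicated partition function

### 4.1 Analytic continuation in the number of replicas

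For real $n$, define

$$\mathcal Z(n)=E\Big[\Big(\int_{-\infty}^\infty dx\ e^{\,W_x-n|x|-cx^2}\Big)^n\Big]. \tag{29}$$

For a positive integer $n$, the Gaussian average gives the translation-invariant replica interaction:

$$\mathcal Z(n)=\int_{\mathbb R^n}dx\ \exp\Big(-c\sum_ix_i^2-\sum_{i<j}|x_i-x_j|\Big). \tag{30}$$

This is also the partition function of a one-dimensional self-gravitating gas in a harmonic trap.

We claim that $\mathcal Z$ extends to an entire function, with

$$\mathcal Z(0)=1,\qquad\mathcal Z'(0)=E(\ln Z). \tag{31}$$

Following [6], we measure the random potential from the mean of its two end values. For integers $L\ge1$, set

$$T_L=\int_{-L}^Le^{W_x-cx^2}dx,\qquad \mathcal E_L=e^{-n(W_L+W_{-L})/2-n^2L/2},\qquad \mathcal Z_L(n)=E(T_L^n\,\mathcal E_L).$$

Each $\mathcal Z_L$ is entire, and $\mathcal Z_L'(0)=E(\ln T_L)\to E(\ln Z)$. For real $n$, the Cameron–Martin formula identifies $\mathcal Z_L(n)$ with (29) restricted to $[-L,L]$. So $\mathcal Z_L(n)\to\mathcal Z(n)$ by dominated convergence.

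Since $\mathcal E_L$ is a martingale, $\mathcal Z_{L+1}-\mathcal Z_L=E[(T_{L+1}^n-T_L^n)\mathcal E_{L+1}]$. Moreover,

$$|T_{L+1}^n-T_L^n|\le|n|\,(T_{L+1}-T_L)\,\big(T_1^{\mathrm{Re}\,n-1}+Z^{\mathrm{Re}\,n-1}\big).$$

Hölder's inequality then gives $|\mathcal Z_{L+1}-\mathcal Z_L|\le Ce^{CL-cL^2}$, locally uniformly in $n\in\mathbb C$. The convergence is thus locally uniform, which proves the claim.

### 4.2 An integral representation of $\mathcal Z(n)$

We now show that, for every complex $n$,

$$\boxed{\ \frac{e^{-n^3/12c}}{\Gamma(1+n)}\,\mathcal Z(n)=\frac1{2\pi i}\int_{\mathcal C}\frac{e^{-nz/\epsilon}\,dz}{\mathcal A(z+i\pi\epsilon)\,\mathcal A(z-i\pi\epsilon)}\ } \tag{32}$$

We shall identify both sides with the same series when $n$ is large and negative.

**The left side.** For $s>0$ we have $\psi(y,-s/2c)^2=e^{sy+s^3/12c}\,\phi(y,-s/2c)^2$. The last factor is the Laplace transform, at $e^y$, of the integral in (29) with $n=-s$. Integrating over $y$ and using (23), we get

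$$e^{s^3/12c}\,\Gamma(s)\,\mathcal Z(-s)=\sum_kb_k^2\,e^{-\lambda_ks/c}. \tag{33}$$

To compute $b_k$, split the integral defining $R_\lambda$ at $t=-2$. By (25),

$$\frac{\chi_\lambda(y)}{\epsilon D(\lambda)}=\int_{-2}^\infty dt\ e^{-\lambda t}\psi(y,t)+e^{2\lambda}\Big(e^{-H}(H-\lambda)^{-1}\psi(\cdot,-1)\Big)(y). \tag{34}$$

Both sides are meromorphic, so this holds for all $\lambda$ outside the spectrum. The residues at $\lambda_k$ give $\kappa_kf_{\lambda_k}/(\epsilon D'(\lambda_k))=-b_k\varphi_k$. Squaring, and using (16) and (17), we find

$$\epsilon^2b_k^2=-\frac{\kappa_k}{D'(\lambda_k)}=\frac{\pm2\pi i}{D'(\lambda_k)\,D(\lambda_k\pm2\pi ic)}. \tag{35}$$

**The right side.** Consider

$$J(s)=\frac1{2\pi i}\int_{\lambda_*-i\infty}^{\lambda_*+i\infty}\frac{e^{-\lambda s/c}\,d\lambda}{D(\lambda+i\pi c)\,D(\lambda-i\pi c)} .$$

By (19), $J$ is entire. In order to move the contour to the right, we need a lower bound on $D$.

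Since $N(\Lambda)=O(\Lambda^{7/4})$, for each large integer $j$ there is a point $X_j\in[j,j+1]$ at distance at least $j^{-2}$ from the spectrum. By (24) and (34),

$$|\chi_{X_j}(y)/D(X_j)|\le Cj^2e^{2j}\qquad\text{for all }y\ge0 .$$

Choose $y$ so that $r=C_1j$, with $C_1$ large enough that (14) gives $|\eta|\ge\frac12$. Then (13) shows that $|D(X_j)|\ge e^{-C_2j}$ for large $j$.

Keeping only the factor $k=0$ in (18) and applying the Cauchy–Schwarz inequality, we obtain

$$\int_{\mathrm{Re}\,\lambda=X_j}\frac{|e^{-\lambda s/c}|\,|d\lambda|}{|D(\lambda+i\pi c)D(\lambda-i\pi c)|}\le\pi(X_j-\lambda_0)\,e^{2C_2j-js/c}.$$

This tends to zero when $s>2cC_2$. For fixed $j$, (18) with $v'=1$ shows that $|D(x+iv)|\to\infty$ as $|v|\to\infty$, uniformly for $\lambda_*\le x\le X_j$. So the horizontal segments contribute nothing.

For $s>2cC_2$, it follows that $J(s)$ is minus the sum of the residues at the simple poles $\lambda_k\pm i\pi c$. By (35), these residues are

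$$\pm\frac{\epsilon^2b_k^2}{2\pi i}\,e^{-\lambda_ks/c}\,e^{\mp i\pi s}.$$

Summing them and using (33) gives

$$J(s)=\epsilon^2\,\frac{\sin\pi s}{\pi}\sum_kb_k^2e^{-\lambda_ks/c}=\epsilon^2\,\frac{e^{s^3/12c}}{\Gamma(1-s)}\,\mathcal Z(-s).$$

The first and last members are entire, so they agree for all $s$. The substitution $s=-n$, $\lambda=-\epsilon^2z$ yields (32). The condition on $\mathcal C$ ensures that $\lambda_*<c(1-\ln c)\le\lambda_0$.

At $n=0$, (32) reads

$$\frac1{2\pi i}\int_{\mathcal C}\frac{dz}{\mathcal A(z+i\pi\epsilon)\,\mathcal A(z-i\pi\epsilon)}=1. \tag{36}$$

By (31), the derivative of the left side of (32) at $n=0$ is $E(\ln Z)+\gamma$. This proves (7).

### 4.3 Asymptotic expansion at low temperature

Put $\tilde G=G-\gamma$ and

$$\mathcal B(z)=\mathcal A(z-2\epsilon\gamma)=E\big[e^{-\epsilon^3S}\mathrm{Ai}(z+2\epsilon\tilde G)\big],\qquad\mathcal B^\pm(z)=\mathcal B(z\pm i\pi\epsilon).$$

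For small $\epsilon$, (7) and (36) give

$$E(\ln Z)=\gamma-\frac1{2\pi i\,\epsilon}\int_{-i\infty}^{i\infty}\frac{z\,dz}{\mathcal B^+\mathcal B^-}. \tag{37}$$

The Appendix shows that the Taylor expansion of the integrand in $\epsilon$ may be integrated term by term, to any order. We compute the first terms, writing $\zeta_j=\zeta(j)$.

From (5), and from Euler's sums $\sum_{k<l}k^{-1}l^{-2}=\zeta_3$ and $\sum_{k<l}(k^{-2}l^{-2}+k^{-1}l^{-3})=\zeta_4$, we have

$$E\tilde G^2=\zeta_2,\quad E\tilde G^3=2\zeta_3,\quad E\tilde G^4=\tfrac{27}2\zeta_4,\quad ES=4\zeta_3,\quad E(S\tilde G)=6\zeta_4 .$$

Let $\varrho=\mathrm{Ai}'/\mathrm{Ai}$, so that $\varrho'=z-\varrho^2$. Using $\zeta_2^2=\frac52\zeta_4$, we find

$$\ln\frac{\mathcal B}{\mathrm{Ai}}=2\zeta_2z\,\epsilon^2+\tfrac43\zeta_3(2z\varrho-1)\,\epsilon^3+\zeta_4(4z^2+6\varrho)\,\epsilon^4+\cdots,$$

$$\ln\frac{\mathcal B^+\mathcal B^-}{\mathrm{Ai}^2}=\zeta_2(6\varrho^2-2z)\,\epsilon^2+\tfrac83\zeta_3(2z\varrho-1)\,\epsilon^3-\zeta_4(45\varrho^4-60z\varrho^2+3\varrho+7z^2)\,\epsilon^4+\cdots .$$

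In terms of $\Omega=\mathrm{Ai}^{-2}$, this becomes

$$\frac1{\mathcal B^+\mathcal B^-}=\Omega-\zeta_2\epsilon^2\,\Omega''+\tfrac83\zeta_3\epsilon^3\,(z\Omega)'+\zeta_4\epsilon^4\big(\tfrac34\Omega''''+6\Omega'\big)+\cdots .$$

Each correction is a total derivative, in agreement with (36). The limit $\epsilon\to0$ of (36) gives $\int\Omega\,dz=2\pi i$. Integrating by parts in (37), we arrive at

$$E(\ln Z)=\frac m\epsilon+\gamma-\frac83\,\zeta(3)\,m\,\epsilon^2+\frac{\pi^4}{15}\,\epsilon^3+O(\epsilon^4),\qquad m=-\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{z\,dz}{\mathrm{Ai}(z)^2}. \tag{38}$$

The leading term is the Daniels–Skyrme formula, with $m=2^{1/3}\times0.99619\ldots$ [11, 14]. The constant $\gamma-\ln\alpha$ in $-\beta E(F)$ is the one found for a box in [1, 6]. For a box, the next term of $-\beta E(F)$ is linear in the temperature. In the harmonic well that term vanishes.

### 4.4 Energy decay for the viscous Burgers equation

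Let $\Phi(c)=E(\ln Z)$, and denote thermal averages by a bar. Then $\Phi'(c)=-E(\overline{x^2})$. Completing the square, and using the stationarity of the increments of $W$, gives $E\big(\ln\overline{e^{\theta x}}\big)=\theta^2/4c$. This is the identity of [9], and it implies $E(\overline{x^2}-\bar x^2)=1/2c$. Hence

$$E(\bar x^2)=-\Phi'(c)-\frac1{2c}.$$

Now let $t$ denote time, and let $u$ be the Hopf–Cole solution of

$$\partial_tu+u\,\partial_xu=\nu\,\partial_x^2u,\qquad u(x,0)=\sqrt\sigma\,dB_x/dx .$$

Then $-t\,u(0,t)$ is the thermal mean position in the potential (2), with $g=1/t$, $g_1=0$ and $\beta=1/2\nu$. Therefore, for all $t>0$ and $\nu>0$,

$$E\big(u(x,t)^2\big)=\Big(\frac{2\sigma}t\Big)^{2/3}\Big(-c^{4/3}\,\Phi'(c)-\frac{c^{1/3}}2\Big),\qquad c=\frac{16\nu^3}{\sigma^2t}, \tag{39}$$

where $\Phi$ is given by (7).

The function $\Phi$ is convex and has an expansion to all orders. Bounding $\Phi'$ between difference quotients whose step is a high power of $c$ shows that this expansion may be differentiated. With $\epsilon=c^{1/3}$, we obtain

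$$E(u^2)=\Big(\frac{2\sigma}t\Big)^{2/3}\Big(\frac m3-\frac\epsilon2+\frac{16}9\,\zeta(3)\,m\,\epsilon^3-\frac{\pi^4}{15}\,\epsilon^4+O(\epsilon^5)\Big). \tag{40}$$

The first term is the known inviscid decay law.

## Appendix: control of the remainder at low temperature

Here the constants do not depend on $\epsilon$. Put $\ell=\ln(1/\epsilon)$ and $z=iv$. On the imaginary axis,

$$|\mathrm{Ai}(z)|\ge\delta(1+|v|)^{-1/4}e^{-\frac23\mathrm{Re}\,z^{3/2}},\qquad-\tfrac23\mathrm{Re}\,z^{3/2}=\tfrac{\sqrt2}3|v|^{3/2},$$

and $\varrho$ and its derivatives grow at most polynomially.

**The range $|v|\le\ell$.** For $|v|\le\ell+1$, apply Taylor's formula in $\epsilon$ to $e^{-\epsilon^3S}\mathrm{Ai}(z+2\epsilon\tilde G)$. By (8), the remainder of order $N$ is at most

$$\epsilon^N|\mathrm{Ai}(z)|\,e^{2\epsilon|z|^{1/2}|\tilde G|}$$

times a polynomial in $|v|$, $|\tilde G|$ and $S$. For small $\epsilon$ we have $2\epsilon|z|^{1/2}\le\frac14$, so this bound is integrable. Thus $\mathcal B/\mathrm{Ai}$ has an expansion whose coefficients are polynomials in $z$ and $\varrho$, with remainder $O\big(\epsilon^N(1+|v|)^{C_N}\big)$.

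The shifts $\pm i\pi\epsilon$ stay on the imaginary axis, and the ratios $\mathcal B^\pm/\mathrm{Ai}$ tend to $1$ uniformly for $|v|\le\ell$. Hence $\mathrm{Ai}^2/(\mathcal B^+\mathcal B^-)$ has an expansion of the same kind. Its remainder, integrated against $(1+|z|)|\Omega|$, is $O(\epsilon^N)$.

**The range $|v|>\ell$.** By (8), $\mathcal B\to\mathrm{Ai}$ locally uniformly. By Hurwitz's theorem, two zeros of $\mathcal B$ therefore stay bounded as $\epsilon\to0$. Apply (18) to $\mathcal B$ with $v'=\ell-1$, and keep only the two corresponding factors. This gives

$$|\mathcal B^\pm(iv)|\ge\delta\,|\mathrm{Ai}(i(\ell-1))|\,(v/\ell)^2 .$$

This range thus contributes $O\big(\ell^2|\mathrm{Ai}(i(\ell-1))|^{-2}\big)$ to the integral of $(1+|z|)/|\mathcal B^+\mathcal B^-|$, which is smaller than any power of $\epsilon$. The contribution of this range to each term of the expansion is also smaller than any power of $\epsilon$. This justifies the termwise integration in Section 4.3.
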